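\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue,urlcolor=blue]{hyperref}

\allowdisplaybreaks
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{problem}[theorem]{Problem}
\newtheorem{conjecture}{Conjecture}

\newcommand{\N}{\mathbb N}
\newcommand{\R}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\E}{\mathbb E}
\newcommand{\cB}{\mathcal B}
\DeclareMathOperator{\Var}{Var}

\begin{document}

\title{A sharp degree threshold for approximation and log-concavity of chromatic polynomials}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Write $P_G(x)$ for the chromatic polynomial of a graph $G$ with $n$ vertices and maximum degree $\Delta$. It has long been conjectured that $P_G(k)$ can be approximated in polynomial time for all integers $k\ge\Delta+1$, and that the Glauber dynamics on $k$-colorings mixes rapidly for $k\ge\Delta+2$. We prove that $P_G(k)$ has a fully polynomial randomized approximation scheme for all $k\ge\Delta$. For even $k\ge4$ this is best possible unless $\mathrm{NP}=\mathrm{RP}$. We also prove that the Wang--Swendsen--Koteck\'y dynamics mixes in polynomial time for all $k\ge\Delta+1$, and that the Glauber dynamics mixes in time $O(n\log n)$ for all fixed $\Delta$ and $k\ge\Delta+2$. Finally, the generating polynomial of the numbers of $k$-colorings of the induced subgraphs of $G$ is log-concave for $k\ge\Delta$, and this bound is sharp. The proofs realize the number of colorings as the degree of a rational map and apply the Hodge index theorem.
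\end{abstract}

\smallskip
\noindent\textbf{Keywords:} chromatic polynomial, log-concavity, approximate counting, Glauber dynamics, Hodge index theorem

\smallskip
\noindent\textbf{Mathematics Subject Classification: 05C31, 05C15, 60J10, 68W25, 14C17}

\section{Introduction}\label{sec:intro}

All graphs in this paper are finite and simple. For a graph $G=(V,E)$ and $v\in V$, let $N(v)$ be the neighborhood of $v$, let $d(v)=|N(v)|$, and let $\Delta=\Delta(G)$ be the maximum degree. For $S\subseteq V$, the subgraphs induced by $S$ and by $V\setminus S$ are $G[S]$ and $G-S$. Put $\N=\{1,2,\dots\}$ and $[k]=\{1,\dots,k\}$. A map $V\to[k]$ is a \emph{proper $k$-coloring} if adjacent vertices receive different values. The number of such maps is the value $P_G(k)$ of the \emph{chromatic polynomial} of $G$.

The coefficients of $P_G(x)$ obey inequalities from algebraic geometry. Huh~\cite{Huh} showed that their absolute values are log-concave by interpreting them as intersection numbers. The values $P_G(k)$ are less well understood. Welsh's conjecture that $P_G(k)^2\ge P_G(k-1)P_G(k+1)$ was refuted by Seymour~\cite{Sey}. The inequality does hold when there are enough colors: Fadnavis~\cite{Fad} proved it for $k>C\Delta+1$ with a constant $C<10$, and Zhang and Dong~\cite{ZD} proved it for all real $k\ge|V|-1$. These results raise the general question of how many colors are needed before the colorings of every graph behave regularly.

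The most studied form of this question is computational. Evaluating $P_G(k)$ exactly is \#P-hard for any fixed $k,\Delta\ge3$~\cite{BDGJ}. One therefore asks for a \emph{fully polynomial randomized approximation scheme} (FPRAS). This is an algorithm which, given a graph $G$ of order $n$, an integer $k$ and $0<\varepsilon<1$, runs in time polynomial in $n$, $k$ and $1/\varepsilon$, and with probability at least $3/4$ returns a number between $(1-\varepsilon)P_G(k)$ and $(1+\varepsilon)P_G(k)$.

\begin{conjecture}[see, e.g., \cite{WYZ}]\label{conj:count}
There is an FPRAS for $P_G(k)$ when $k\ge\Delta(G)+1$.
\end{conjecture}

The usual approach is to sample colorings by a Markov chain. A step of the \emph{Glauber dynamics} picks a uniformly random vertex and gives it a uniformly random color not present on its neighbors. A step of the \emph{Wang--Swendsen--Koteck\'y (WSK) dynamics}~\cite{WSK} picks a uniformly random pair of colors and swaps them, independently with probability $1/2$, on each component of the subgraph induced by the vertices of these two colors. The \emph{mixing time} is the least number of steps after which, from every initial coloring, the total variation distance to the uniform distribution is at most $1/4$.

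\begin{conjecture}[\cite{Jer}; see also \cite{LO,Yang}]\label{conj:glauber}
If $k\ge\Delta(G)+2$, then the mixing time of the Glauber dynamics is polynomial in the order of $G$.
\end{conjecture}

Both statements were obtained for $k>2\Delta$ by Jerrum~\cite{Jer} (see also~\cite{SS}), and for $k>11\Delta/6$ by Vigoda~\cite{Vig}. After improvements in~\cite{CDMPP,CV,LO}, Yang~\cite{Yang} recently reached $k\ge(1+1/e+\gamma)\Delta$ for every $\gamma>0$ and all large $\Delta$. Fewer colors are known to suffice for special classes: $(1+\gamma)\Delta$ for girth at least five and large $\Delta$~\cite{CL}, $\Delta+3$ for girth large in terms of $\Delta$~\cite{CLMM}, and $\Delta+5$ for line graphs~\cite{Haqi}. Criteria for rapid mixing of the WSK dynamics were given in~\cite{WYZ}.

We prove Conjecture~\ref{conj:count}, with one color to spare and no bound on the degree.

\begin{theorem}\label{thm:count}
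There is an FPRAS for $P_G(k)$ on the class of all pairs $(G,k)$ with $k\in\N$ and $k\ge\Delta(G)$.
\end{theorem}

Part (ii) of the next theorem establishes Conjecture~\ref{conj:glauber} for every fixed maximum degree.

\begin{theorem}\label{thm:mix}
Let $G$ be a graph of order $n\ge2$ and maximum degree $\Delta\ge1$, and let $k\in\N$.
\begin{enumerate}
\item[(i)] If $k\ge\Delta+1$, then the WSK dynamics has spectral gap at least $\frac{k-\Delta}{k(k-1)}$, and its mixing time is $O(k^2n\log k)$ with an absolute implied constant.
\item[(ii)] If $k\ge\Delta+2$, then the Glauber dynamics has mixing time at most $Cn\log n$, where $C$ depends only on $\Delta$ and $k$.
\end{enumerate}
\end{theorem}

The same method gives a log-concavity theorem for the values of chromatic polynomials. Here the number of colors is fixed and the vertex set varies. We do not obtain Welsh's inequality itself in this range; see Problem~\ref{prob:welsh}.

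\begin{theorem}\label{thm:lc}
Let $G=(V,E)$ be a graph of order $n\ge1$, and let $k\in\N$ with $k\ge\Delta(G)$. Then
$$
g(z)=\sum_{S\subseteq V}P_{G[S]}(k)\prod_{v\in S}z_v
$$
is a log-concave function on $\R_{\ge0}^V$. Moreover, the numbers $p_j=\sum_{|S|=j}P_{G[S]}(k)$ satisfy $p_j^2\ge\frac{j+1}{j}\,p_{j-1}p_{j+1}$ for $1\le j\le n-1$.
\end{theorem}

\noindent\textbf{Remark}.
Each of these bounds on $k$ is sharp in the following sense. Galanis, \v{S}tefankovi\v{c} and Vigoda~\cite{GSV} proved that for even $k\ge4$ and $\Delta>k$ there is no FPRAS on triangle-free $\Delta$-regular graphs unless $\mathrm{NP}=\mathrm{RP}$. So Theorem~\ref{thm:count} determines the exact threshold for all such $k$. The WSK dynamics is reducible on the triangular prism when $k=\Delta=3$, and the Glauber dynamics cannot move on $K_{\Delta+1}$ when $k=\Delta+1$. The Hessian of $\log g$ at $0$ is $-k(kI+A)$, where $A$ is the adjacency matrix of $G$. Hence $g$ is not log-concave when $G$ is $\Delta$-regular and bipartite and $k<\Delta$.

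\medskip
Our starting point is that, for $k\ge\Delta$, the number $P_G(k)$ is the degree of the rational map
\begin{equation}\label{eq:map}
\CC^V\dashrightarrow\CC^V,\qquad t\longmapsto\left(\frac{(t_v-1)(t_v-2)\cdots(t_v-k)}{\prod_{u\in N(v)}(t_v-t_u)}\right)_{v\in V}.
\end{equation}
This leads to Theorem~\ref{thm:lc}. We then let the roots $1,\dots,k$ move and collide in pairs. This produces an algebraic surface on which functions of a coloring define divisors, and the Hodge index theorem becomes a bound on their variance.

The use of intersection numbers to prove log-concavity follows Huh~\cite{Huh} and Br\"and\'en and Huh~\cite{BH}. The fibers of \eqref{eq:map} consist of zeros of vector fields tangent to the graphic arrangement, and such fields were related to characteristic polynomials by Solomon and Terao~\cite{ST}. Reading an inequality of Hodge type as a spectral gap goes back to Hilbert (see~\cite{SvH}), and is central to the sampling of matroid bases in~\cite{ALOV}.

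Section~\ref{sec2} studies the equations behind \eqref{eq:map}. Section~\ref{sec3} contains the variance inequality and a counting form of Brooks' theorem. The three theorems are deduced in Section~\ref{sec4}, and Section~\ref{sec5} lists what remains open.

\section{Preliminaries}\label{sec2}

We use the following standard facts about complex varieties.

\begin{enumerate}
\item[(F1)] (Hodge index theorem \cite[Theorem V.1.9]{Har}.) If $D$ and $H$ are real divisors on a smooth irreducible projective surface and $H^2>0$, then $(D\cdot H)^2\ge D^2H^2$.
\item[(F2)] (Khovanskii--Teissier inequalities \cite[Section 1.6]{Laz}.) If $h$ and $h'$ are nef classes on an irreducible projective variety of dimension $n$, then the sequence $(h^{n-j}h'^j)_{0\le j\le n}$ is log-concave. Also, $h\mapsto(h^n)^{1/n}$ is concave on the nef cone.
\item[(F3)] (Bertini's theorems \cite[Section II.6.3]{Sha}, \cite[Theorem 3.3.1]{Laz}.) Let $X\to\CC^\ell$ be a dominant morphism with $X$ irreducible. The preimage of a general line is irreducible. If the function field of $\CC^\ell$ is algebraically closed in that of $X$, then a general fiber is irreducible.
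\end{enumerate}

Let $G=(V,E)$ be a graph in which each vertex $v$ has a nonempty list $L(v)\subseteq[q]$. Let $\Omega$ be the set of proper colorings $\sigma$ with $\sigma(v)\in L(v)$ for all $v$. Fix $M\in\N$ and multiplicities $m_1,\dots,m_q\in[M]$. For $t\in\CC^V$, $c\in\CC^q$ and $\sigma:V\to[q]$, put
$$
f_v(t,c)=\prod_{a\in L(v)}(t_v-c_a)^{m_a},\qquad m(\sigma)=\prod_{v\in V}m_{\sigma(v)},\qquad c_\sigma=(c_{\sigma(v)})_{v\in V}.
$$
Given polynomials $Q_v\in\CC[t]$ with $\deg Q_v\le\deg f_v$ and parameters $(y,c)\in\CC^V\times\CC^q$, consider the following system in the unknown $t$:
\begin{equation}\label{eq:sys}
f_v(t,c)=y_vQ_v(t)\quad\text{and}\quad Q_v(t)\ne0\qquad\text{for all }v\in V.
\end{equation}

\begin{lemma}\label{lem:sol}
The system \eqref{eq:sys} has the following properties.
\begin{enumerate}
\item[(i)] If $\deg Q_v<\deg f_v$ for all $v$, then the solutions remain bounded as $(y,c)$ ranges over a bounded set.
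\item[(ii)] Suppose that $(t_v-t_u)^M$ divides $Q_v$ whenever $uv\in E$. Let $\beta\in\CC^q$ have distinct coordinates, with $Q_v(\beta_\sigma)\ne0$ for all $v\in V$ and $\sigma\in\Omega$. Let $\rho>0$ be sufficiently small, and let $(y,c)$ be sufficiently close to $(0,\beta)$ in terms of $\rho$. Then every solution is within distance $\rho$ of $\beta_\sigma$ for some $\sigma\in\Omega$. If no $y_v$ is zero, then for each $\sigma\in\Omega$ exactly $m(\sigma)$ solutions are within distance $\rho$ of $\beta_\sigma$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $c$ be bounded, and let $v$ maximize $|t_v|$. If $|t_v|$ is large, then $|f_v|\ge(|t_v|/2)^{\deg f_v}$, while $|Q_v|=O(|t_v|^{\deg Q_v})$. This proves (i). It also shows that in (ii) the solutions are bounded when $y$ is small.

As $(y,c)\to(0,\beta)$, it follows that $f_v(t,c)\to0$ for all $v$, uniformly over the solutions. So each solution $t$ is close to $\beta_\sigma$ for some $\sigma\in\prod_vL(v)$.

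Suppose that $\sigma$ is not proper. Among the vertices having a neighbor of the same color, choose $v$ with $\epsilon=|t_v-c_{\sigma(v)}|$ largest, and let $u$ be such a neighbor of $v$. Then $0<|t_v-t_u|\le2\epsilon$, and we may assume $\epsilon\le1$. Since $m_{\sigma(v)}\le M$, there is a constant $C$ independent of $t$, $y$ and $c$ such that
$$
|f_v(t,c)|\ge\epsilon^M/C\qquad\text{and}\qquad|Q_v(t)|\le C\epsilon^M.
$$
Thus $|y_v|\ge C^{-2}$, which is false for small $y$.

Now let $\sigma\in\Omega$. Near $(t,c)=(\beta_\sigma,\beta)$ we can write $f_v/Q_v=x_v^{m_{\sigma(v)}}$, where $x_v$ is the product of $t_v-c_{\sigma(v)}$ and a nonvanishing holomorphic function. The map $(t,c)\mapsto(x,c)$ is biholomorphic near this point. In the new coordinates the system reads $x_v^{m_{\sigma(v)}}=y_v$ for all $v$, and this has $m(\sigma)$ solutions when no $y_v$ is zero.
\end{proof}

From now on, unless stated otherwise, we take
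$$
Q_v(t)=\prod_{u\in N(v)}(t_v-t_u)^M,\qquad s_v=\deg f_v-\deg Q_v,\qquad Z=\sum_{\sigma\in\Omega}m(\sigma),
$$
and $U=\{t\in\CC^V:t_u\ne t_v\text{ for all }uv\in E\}$. For $\xi\ne0$, the system \eqref{eq:sys} is invariant under
\begin{equation}\label{eq:scale}
t\mapsto\xi t,\qquad c\mapsto\xi c,\qquad y_v\mapsto\xi^{s_v}y_v.
\end{equation}
In the next two lemmas we assume that
\begin{equation}\label{eq:hyp}
r:=\min_{v\in V}s_v\ge1\qquad\text{and}\qquad m(\sigma_0)=1\ \text{ for some }\sigma_0\in\Omega.
\end{equation}
Define $\Phi:U\times\CC^q\to\CC^V\times\CC^q$ by $\Phi(t,c)=(y,c)$, where $y_v=f_v(t,c)/Q_v(t)$. By Lemma~\ref{lem:sol}(ii), the fibers of $\Phi$ over some nonempty Euclidean open set have exactly $Z$ points. Hence there is a dense Zariski open set $\cB\subseteq\CC^V\times\CC^q$ over which $\Phi$ is an unramified covering with $Z$ sheets. We need this covering to stay connected over a line on which $y$ is constant.

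\begin{lemma}\label{lem:line}
Assume \eqref{eq:hyp}. There are $w\in(\CC\setminus\{0\})^V$ and $\alpha,\beta\in\CC^q$ with the following properties.
\begin{enumerate}
\item[(i)] The coordinates of $\beta$ are distinct, and so are the numbers $\zeta_{ab}=(\alpha_b-\alpha_a)/(\beta_a-\beta_b)$ for $1\le a<b\le q$.
\item[(ii)] The preimage under $\Phi$ of $\cB\cap\{(w,\alpha+\zeta\beta):\zeta\in\CC\}$ is nonempty and connected.
\end{enumerate}
\end{lemma}

\begin{proof}
The map $\Phi$ makes $\CC(y)$ a subfield of $\CC(t,c)$. We first show that it is algebraically closed in $\CC(t,c)$.

Let $K=\CC(y,\tilde c)$, where $\tilde c_1,\dots,\tilde c_q$ are new indeterminates. Consider the equations
$$
f_v(\tilde t,\tilde c)=\epsilon^{s_v}y_vQ_v(\tilde t)\qquad(v\in V)
$$
over $K[[\epsilon]]$. By \eqref{eq:hyp}, their reduction modulo $\epsilon$ has the solution $\tilde c_{\sigma_0}$, at which the Jacobian matrix is diagonal and invertible. Hensel's lemma lifts it to a solution $\tilde t\in K[[\epsilon]]^V$. Since $\sigma_0$ is proper, $Q_v(\tilde t)\ne0$ for all $v$.

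By \eqref{eq:scale}, $\Phi$ maps $(\tilde t/\epsilon,\tilde c/\epsilon)$ to $(y,\tilde c/\epsilon)$. The $|V|+q$ coordinates of the image are algebraically independent over $\CC$, so the same holds for those of $(\tilde t/\epsilon,\tilde c/\epsilon)$. Thus $(t,c)\mapsto(\tilde t/\epsilon,\tilde c/\epsilon)$ embeds $\CC(t,c)$ in $K((\epsilon))$ and fixes $\CC(y)$. Now $\CC(y)$ is algebraically closed in $K$, and $K$ is algebraically closed in $K((\epsilon))$. This proves the assertion.

By (F3), for general $w$ the fiber $\{y=w\}$ of the irreducible variety $\Phi^{-1}(\cB)$ is irreducible. It is mapped by $c$ onto a dense open subset of $\CC^q$. By (F3) again, the preimage in this fiber of a general line $\{\alpha+\zeta\beta\}$ is irreducible, and hence connected. General $\alpha$ and $\beta$ also satisfy (i).
\end{proof}

\section{Key lemmas}\label{sec3}

For an assignment $\tau$ of colors to a set of vertices and for $a<b$, let $\tau^{ab}$ be the assignment obtained by identifying the colors $a$ and $b$. Fix a partition $V=V_1\cup\dots\cup V_p$, and write $\sigma_i$ for the restriction of $\sigma$ to $V_i$, where $i\in[p]$. Let $F_i$ be a real function of $\sigma_i$, and put
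$$
F(\sigma)=F_1(\sigma_1)+\dots+F_p(\sigma_p).
$$
For a random coloring $\sigma$, define
$$
\bar F_{i,ab}=\E\bigl[F_i\mid\sigma_i^{ab}\bigr]\qquad\text{and}\qquad\mathcal E_{i,ab}=\E\bigl[(F_i-\bar F_{i,ab})^2\bigr].
$$
We shall use two partitions: the one with $p=1$, for which $F$ is arbitrary, and the partition into single vertices.

\begin{lemma}\label{lem:hodge}
Assume \eqref{eq:hyp}, and choose $\sigma\in\Omega$ with probability $m(\sigma)/Z$. Then
$$
r\Var F\le\sum_{i=1}^p\sum_{a<b}(m_a+m_b)\,\mathcal E_{i,ab}.
$$
\end{lemma}

\begin{proof}
Write $e_{ab}=m_a+m_b$, and take $w,\alpha,\beta$ from Lemma~\ref{lem:line}. For $(\zeta,\eta)\in\CC^2$, put
\begin{equation}\label{eq:plane}
c=\alpha+\zeta\beta,\qquad y_v=w_v(1-\eta/i)\quad\text{for }i\in[p],\ v\in V_i.
\end{equation}
Pulling back $\Phi^{-1}(\cB)\to\cB$ along \eqref{eq:plane} gives a $Z$-sheeted covering $\Sigma$ of a dense Zariski open subset of $\CC^2$. Each component of $\Sigma$ maps onto this subset, and the part of $\Sigma$ over $\eta=0$ is nonempty and connected by Lemma~\ref{lem:line}(ii). Hence $\Sigma$ is connected. Being smooth, it is an irreducible surface.

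We next compactify the base. Glue the $(\zeta,\eta)$-plane to a second chart with coordinates $(\zeta',\eta')=(1/\zeta,\eta/\zeta^r)$. The result is the total space of $\mathcal O_{\PP^1}(r)$, which is an open subset of a Hirzebruch surface $Y_0$. The closure $\Gamma_i$ of the line $\eta=i$ is given in the second chart by $\eta'=i\zeta'^r$. The curves $\Gamma_1,\dots,\Gamma_p$ are linearly equivalent and have self-intersection $r$. Distinct ones meet only at the origin $o$ of the second chart.

To blow up a point of $\Gamma_i$ \emph{$e$ times along $\Gamma_i$} means to blow up the point, then the point above it on the strict transform of $\Gamma_i$, and so on, $e$ times in all. For all $i$ and $a<b$, blow up the point $(\zeta,\eta)=(\zeta_{ab},i)$ exactly $e_{ab}$ times along $\Gamma_i$. Also blow up $o$ exactly $r$ times along $\Gamma_1$. These last $r$ blow-ups are along every $\Gamma_i$, and they separate these curves. Call the resulting surface $Y$. The total transform of $\Gamma_i$ in $Y$ is
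\begin{equation}\label{eq:total}
\Lambda_i+R_0+\sum_{a<b}R_{i,ab},
\end{equation}
where $\Lambda_i$ is the strict transform, and $R_0$ and $R_{i,ab}$ are effective divisors lying above $o$ and $(\zeta_{ab},i)$. The curves $\Lambda_i$ are pairwise disjoint, $R_0$ does not depend on $i$, and
\begin{equation}\label{eq:base}
R_0^2=-r,\qquad\Lambda_i\cdot R_0=r,\qquad\Lambda_i\cdot R_{i,ab}=e_{ab},\qquad\Lambda_i^2=-\sum_{a<b}e_{ab}.
\end{equation}
At the point where $\Lambda_i$ meets $R_{i,ab}$, the surface $Y$ has local coordinates
\begin{equation}\label{eq:coord}
\delta=c_a-c_b,\qquad\nu=(\eta-i)/\delta^{e_{ab}},
\end{equation}
in which $\Lambda_i$ is the curve $\nu=0$.

By resolution of singularities, there is a smooth irreducible projective surface $X$, birational to $\Sigma$, for which the induced map $\pi:X\to Y$ is a morphism. It has degree $Z$, and each $t_v$ is a rational function on $X$. Over the second chart we use
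$$
t'=\zeta't,\qquad c'=\zeta'\alpha+\beta,\qquad y'_v=\zeta'^{s_v}y_v=w_v\zeta'^{s_v-r}(\zeta'^r-\eta'/i)\quad(v\in V_i).
$$
By \eqref{eq:scale}, both $(t,y,c)$ and $(t',y',c')$ satisfy \eqref{eq:sys} on a dense open subset of $X$. By Lemma~\ref{lem:sol}(i), $t$ is locally bounded over the first chart, and $t'$ is locally bounded over the second. So they are regular there, and the equations $f_v=y_vQ_v$ extend by continuity.

\medskip
\noindent\textbf{Claim 1}.
Let $W\subseteq Y$ be the preimage of a small ball about $o$. Then $\pi^{-1}(W)$ is a disjoint union of open sets $W_\sigma$, $\sigma\in\Omega$, such that $t'$ is close to $\beta_\sigma$ on $W_\sigma$, and $W_\sigma\to W$ is proper of degree $m(\sigma)$.

\smallskip
At $o$ we have $(y',c')=(0,\beta)$. By Lemma~\ref{lem:sol}(ii) and continuity, $t'$ maps $\pi^{-1}(W)$ into a union of small disjoint closed balls about the points $\beta_\sigma$, $\sigma\in\Omega$. Let $W_\sigma$ be the preimage of the ball about $\beta_\sigma$. It is open and closed in $\pi^{-1}(W)$, so it is proper over $W$. The fiber of $\pi$ over a general point is the solution set of \eqref{eq:sys}, so Lemma~\ref{lem:sol}(ii) gives the degree. This proves Claim 1.

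\medskip
\noindent\textbf{Claim 2}.
For each $i$, the points of $\pi^{-1}(\Lambda_i)$ have locally constant labels $\tau\in\prod_{v\in V_i}L(v)$ such that, for all $v\in V_i$, we have $t_v=c_{\tau(v)}$ over the first chart and $t'_v=c'_{\tau(v)}$ over the second.

\smallskip
Let $v\in V_i$. On $\pi^{-1}(\Lambda_i)$ we have $y_v=0$ and hence $f_v(t,c)=0$, and likewise over the second chart. By Lemma~\ref{lem:line}(i), this determines $\tau(v)$ in a locally constant way, except at points $x$ above some $(\zeta_{ab},i)$ where $a,b\in L(v)$ and $t_v(x)=c_a=c_b$.

At such a point $x$, the factors of $f_v$ belonging to colors other than $a$ and $b$ do not vanish. Put $\theta=(t_v-c_b)/\delta$, so that $t_v-c_a=\delta(\theta-1)$. By \eqref{eq:coord}, $y_v=-(w_v/i)\,\delta^{e_{ab}}\nu$. Dividing $f_v=y_vQ_v$ by $\delta^{e_{ab}}$ and by the nonvanishing factors gives
$$
\theta^{m_b}(\theta-1)^{m_a}=\nu\psi,
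$$
where $\psi$ is regular at $x$. So the rational function $\theta$ is integral over the local ring of $X$ at $x$, and is therefore regular at $x$. Where $\nu=0$, it takes only the values $0$ and $1$. Thus it is constant on $\pi^{-1}(\Lambda_i)$ near $x$. Set $\tau(v)=b$ at $x$ if this constant is $0$, and $\tau(v)=a$ if it is $1$. Since $t_v=c_b+\theta\delta$, this agrees with the labels at nearby points. This proves Claim 2.

\medskip
We now split the pullback of each term of \eqref{eq:total} into effective divisors with disjoint supports:
$$
\pi^*\Lambda_i=\sum_\tau A_{i,\tau},\qquad\pi^*R_{i,ab}=\sum_\kappa B_{i,ab,\kappa},\qquad\pi^*R_0=\sum_{\sigma\in\Omega}C_\sigma.
$$
Here $A_{i,\tau}$ is the part with label $\tau$, and $C_\sigma$ is the part lying in $W_\sigma$. Above $R_{i,ab}$, the vector $c$ is constant, its only coincidence is $c_a=c_b$, and $f_v(t,c)=0$ for $v\in V_i$. So $(t_v)_{v\in V_i}$ is locally constant there and records an assignment $\kappa$ of colors to $V_i$ with $a$ and $b$ identified. This defines $B_{i,ab,\kappa}$. Put
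$$
n_i(\tau)=\sum_{\sigma\in\Omega:\ \sigma_i=\tau}m(\sigma).
$$

\noindent\textbf{Claim 3}.
All intersection numbers among these divisors are zero, except possibly the following:
\begin{align*}
C_\sigma^2&=-r\,m(\sigma), & C_\sigma\cdot A_{i,\sigma_i}&=r\,m(\sigma),\\
A_{i,\tau}^2&=-n_i(\tau)\sum_{a<b}e_{ab}, & A_{i,\tau}\cdot B_{i,ab,\tau^{ab}}&=e_{ab}\,n_i(\tau),\\
B_{i,ab,\kappa}^2&=-e_{ab}\sum_{\tau:\ \tau^{ab}=\kappa}n_i(\tau).
\end{align*}

Each pair not listed has disjoint supports. By Claim 1, the part of $\pi^*\Gamma$ in $W_\sigma$ pushes forward to $m(\sigma)\Gamma$, for any divisor $\Gamma$ on $W$. Also, the label on $W_\sigma\cap\pi^{-1}(\Lambda_i)$ is $\sigma_i$. Since $\Lambda_i$ is irreducible and meets $W$, we obtain
$$
\pi_*C_\sigma=m(\sigma)R_0\qquad\text{and}\qquad\pi_*A_{i,\tau}=n_i(\tau)\Lambda_i.
$$
By disjointness, the first four numbers in the claim are
$$
C_\sigma\cdot\pi^*R_0,\qquad C_\sigma\cdot\pi^*\Lambda_i,\qquad A_{i,\tau}\cdot\pi^*\Lambda_i,\qquad A_{i,\tau}\cdot\pi^*R_{i,ab}.
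$$
Their values follow from the projection formula and \eqref{eq:base}. For the fifth, let $H$ be the pullback to $X$ of the common class of the curves $\Gamma_i$. As $B_{i,ab,\kappa}$ lies above a single point of $Y_0$, \eqref{eq:total} gives
$$
0=B_{i,ab,\kappa}\cdot H=\sum_\tau B_{i,ab,\kappa}\cdot A_{i,\tau}+B_{i,ab,\kappa}^2.
$$
This proves Claim 3.

\medskip
Consider the real divisor
$$
D=\sum_{\sigma\in\Omega}F(\sigma)C_\sigma+\sum_i\sum_\tau F_i(\tau)A_{i,\tau}+\sum_i\sum_{a<b}\sum_\kappa\bar F_{i,ab}(\kappa)B_{i,ab,\kappa},
$$
in which any $\tau$ or $\kappa$ of probability zero has coefficient $0$. By Claim 3,
\begin{align*}
\frac{D^2}{Z}&=-r\,\E[F^2]+2r\sum_i\E[FF_i]-\sum_i\sum_{a<b}e_{ab}\,\E\bigl[F_i^2-2F_i\bar F_{i,ab}+\bar F_{i,ab}^2\bigr]\\
&=r\,\E[F^2]-\sum_i\sum_{a<b}e_{ab}\,\mathcal E_{i,ab}.
\end{align*}
Moreover, $H^2=rZ>0$, $H\cdot A_{i,\tau}=r\,n_i(\tau)$ and $H\cdot B_{i,ab,\kappa}=H\cdot C_\sigma=0$. Thus $D\cdot H=rZ\,\E F$. Now (F1) gives $D^2/Z\le r(\E F)^2$, which is the required inequality.
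\end{proof}

Passing to a limit allows real weights and removes the assumption about $\sigma_0$.

\begin{lemma}\label{lem:var}
Let $\lambda_1,\dots,\lambda_q\in(0,1]$ and $s>0$ satisfy $\sum_{a\in L(v)}\lambda_a\ge d(v)+s$ for all $v\in V$. Let $\mu$ be the distribution on $\Omega$ proportional to $\prod_v\lambda_{\sigma(v)}$. Then, under $\mu$,
\begin{equation}\label{eq:var}
s\Var F\le\sum_{i=1}^p\sum_{a<b}(\lambda_a+\lambda_b)\,\mathcal E_{i,ab}.
\end{equation}
\end{lemma}

\begin{proof}
Since $|L(v)|>d(v)$ for all $v$, greedy coloring shows that $\Omega\ne\emptyset$. For $M\in\N$, put $m_a=\lceil M\lambda_a\rceil\le M$. Add to each list a new color of multiplicity $1$ that belongs to no other list, and let $F_i$ be zero on assignments that use a new color. Then $r\ge Ms$, and the coloring that uses only new colors shows that \eqref{eq:hyp} holds.

Apply Lemma~\ref{lem:hodge}, divide by $M$, and let $M\to\infty$. The distribution $m(\sigma)/Z$ tends to $\mu$, and both $\Var F$ and $\mathcal E_{i,ab}$ depend continuously on the distribution. If $a$ or $b$ is new, then $\mathcal E_{i,ab}=0$ under $\mu$, because $\sigma_i^{ab}$ then determines $\sigma_i$ almost surely. The remaining terms give \eqref{eq:var}.
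\end{proof}

The last lemma is needed for the case $k=\Delta$. It counts the steps in the proof of Brooks' theorem by Melnikov and Vizing~\cite{MV}.

\begin{lemma}\label{lem:brooks}
Let $k\ge3$, and let $G$ be a graph of order $n$ with $\Delta(G)\le k$ that does not contain $K_{k+1}$. Then $P_{G-v}(k)\le(nk)^3P_G(k)$ for every vertex $v$.
\end{lemma}

\begin{proof}
All colorings in this proof are proper $k$-colorings of $G-v$. An \emph{$ab$-component} is a component of the subgraph induced by the vertices of colors $a$ and $b$. A \emph{change} swaps $a$ and $b$ on one such component. Call a coloring \emph{extendable} if some color is missing on $N(v)$. There are at most $P_G(k)$ extendable colorings. Changes are reversible, and at most $nk$ colorings are within one change of a given coloring. So it suffices to show that every coloring is within three changes of an extendable one.

Call a coloring \emph{rigid} if it is not within two changes of an extendable one, and let $\sigma$ be rigid. Then $N(v)=\{v_1,\dots,v_k\}$ with $\sigma(v_a)=a$. Call a vertex \emph{free} if some color other than its own is absent from its neighbors in $G-v$. Giving it that color is a change. No $v_a$ is free, so $v_a$ has exactly one neighbor of each other color. The $ab$-component $T_{ab}$ containing $v_a$ also contains $v_b$, since otherwise a change on $T_{ab}$ makes $\sigma$ extendable.

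Take a path from $v_a$ to $v_b$ in $T_{ab}$. An inner vertex that is not free has, besides its two neighbors on the path, exactly one neighbor of each color outside $\{a,b\}$ and no other neighbor. If some inner vertex were free, recoloring the first one would put $v_a$ and $v_b$ in different $ab$-components, and a second change would give an extendable coloring. So no inner vertex is free. Hence $T_{ab}$ is this path, and no vertex is an inner vertex of the paths for two different pairs of colors.

As $G$ contains no $K_{k+1}$, we may assume that $v_1v_2\notin E$. The neighbor $u$ of $v_1$ on $T_{12}$ is then not in $N(v)$. Make the change on $T_{13}$, which meets $T_{12}$ only in $v_1$. In the new coloring, $u$ lies in the $12$-component of $v_2$ and in the $23$-component of $v_1$. By the previous paragraph, the new coloring is not rigid. Hence $\sigma$ is within three changes of an extendable coloring.
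\end{proof}

\section{Proof of the main results}\label{sec4}

In the setting of Lemma~\ref{lem:var} with $q\ge2$, define the \emph{pair chain} on $\Omega$ as follows: choose $a<b$ uniformly at random, and resample $\sigma$ from $\mu$ conditioned on $\sigma^{ab}$. Under this conditioning, the components induced by the colors $a$ and $b$ are independent, and each has at most two admissible colorings. So a step is easy to simulate.

The transition operator is an average of $\binom q2$ orthogonal projections in $L^2(\mu)$. Thus the chain is reversible and has no negative eigenvalues. For $p=1$, its Dirichlet form at $F$ is $\binom q2^{-1}\sum_{a<b}\mathcal E_{1,ab}$. Since $\lambda_a+\lambda_b\le2$, Lemma~\ref{lem:var} shows that its spectral gap is at least $s/(q(q-1))$. By the standard bound \cite[Chapter 12]{LP}, the chain is within total variation distance $\delta$ of $\mu$ after
\begin{equation}\label{eq:time}
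\left\lceil\frac{q(q-1)}{s}\log\frac{1}{\delta\min_\sigma\mu(\sigma)}\right\rceil
\end{equation}
steps.

\begin{proof}[Proof of Theorem~\ref{thm:count}]
For $k\le2$, the value $P_G(k)$ can be computed exactly in polynomial time. Let $k\ge3$. As $\Delta(G)\le k$, any copy of $K_{k+1}$ in $G$ is a component. If there is one, we return $0$, so assume there is none.

We first sample colorings of an arbitrary induced subgraph $J$ of $G$. Put $K=(nk)^3$. Repeated use of Lemma~\ref{lem:brooks} gives
\begin{equation}\label{eq:holes}
P_{J-S}(k)\le K^{|S|}P_J(k)\qquad\text{for all }S\subseteq V(J).
\end{equation}
In particular, $P_J(k)>0$. Give each vertex of $J$ the colors in $[k]$, each of weight $1$, and one private color of weight $\lambda=1/(nK)$. (Allowing defects in order to sample perfect configurations is an idea familiar from matchings~\cite{JS}.) Lemma~\ref{lem:var} applies with $s=\lambda$ and $q\le k+n$, and $\min_\sigma\mu(\sigma)\ge(\lambda/(k+1))^n$. Start the pair chain at the coloring that uses only private colors. By \eqref{eq:time}, it is within distance $\delta$ of $\mu$ after a number of steps polynomial in $n$, $k$ and $\log(1/\delta)$.

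By \eqref{eq:holes}, the total weight of all colorings is
$$
\sum_{S\subseteq V(J)}\lambda^{|S|}P_{J-S}(k)\le(1+\lambda K)^nP_J(k)<3P_J(k).
$$
So a sample from $\mu$ uses no private color with probability at least $1/3$. Conditioned on this event, it is a uniform proper $k$-coloring of $J$. By repeating the experiment, we can sample such a coloring with total variation error $\delta$ in time polynomial in $n$, $k$ and $\log(1/\delta)$.

Now list the vertices as $v_1,\dots,v_n$, and put $J_j=G[\{v_1,\dots,v_j\}]$, with $P_{J_0}(k)=1$. Then
$$
P_G(k)=\prod_{j=1}^n\frac{P_{J_j}(k)}{P_{J_{j-1}}(k)}.
$$
The $j$-th factor is the expected number of colors absent from the neighbors of $v_j$ in a uniform proper $k$-coloring of $J_{j-1}$. This random variable lies in $[0,k]$, and its mean is at least $1/K$ by \eqref{eq:holes}. Take $\delta=\varepsilon/(6nkK)$. By Hoeffding's inequality, the average of $O(\delta^{-2}\log(8n))$ independent samples estimates the factor with relative error at most $\varepsilon/(3n)$, except with probability at most $1/(4n)$. With probability at least $3/4$, the product of the $n$ estimates has relative error at most $\varepsilon$.
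\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:mix}]
For (i), take $q=k$, $L(v)=[k]$, all weights equal to $1$, and $s=k-\Delta$. The pair chain is then the WSK dynamics, and $\min_\sigma\mu(\sigma)\ge k^{-n}$. So (i) follows from the bound on the gap above and from \eqref{eq:time}.

For (ii) we use a theorem of Chen, Liu and Vigoda~\cite{CLV}, which for colorings reads as follows. Suppose that, conditioned on any feasible coloring of any proper subset of the vertices, the uniform distribution has these properties:
\begin{enumerate}
\item[(a)] its Glauber dynamics is irreducible;
\item[(b)] each nonzero probability of an event $\sigma(v)=a$ is at least $b_0>0$;
\item[(c)] $\Var\bigl(\sum_vF_v(\sigma(v))\bigr)\le(1+\eta_0)\sum_v\Var F_v(\sigma(v))$ for all functions $F_v:[k]\to\R$.
\end{enumerate}
Then the mixing time is $O(n\log n)$, with a constant depending only on $\Delta$, $k$, $b_0$ and $\eta_0$. Condition (c) is the variance form of $\eta_0$-spectral independence~\cite{ALO,CLV}. Indeed, the quadratic form of the influence matrix, in the inner product given by the marginals, is $\Var(\sum_vF_v)-\sum_v\Var F_v$.

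Each conditional distribution is uniform on the list colorings of an induced subgraph $J$ in which $|L(v)|\ge d_J(v)+k-\Delta\ge d_J(v)+2$. For (a), give the vertices their target colors one at a time. Before treating $v$, move each neighbor that carries the target color of $v$ to another available color. Such a color exists, and no vertex already treated is moved. For (b), let $a\in L(v)$ and condition further on the colors outside $N(v)\cup\{v\}$. There are at most $k^{\Delta+1}$ completions, and greedy coloring gives one with $\sigma(v)=a$. So we may take $b_0=k^{-\Delta-1}$.

For (c), we may assume that $\E F_v=0$ for all $v$. Apply Lemma~\ref{lem:var} to the partition into single vertices, with all weights $1$ and $s=k-\Delta$. If $\mu_v$ is the distribution of $\sigma(v)$, then
$$
\mathcal E_{v,ab}\le\mu_v(a)F_v(a)^2+\mu_v(b)F_v(b)^2.
$$
Summing over $a<b$ and using \eqref{eq:var}, we obtain
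$$
\Var\Bigl(\sum_vF_v\Bigr)\le\frac{2(k-1)}{k-\Delta}\sum_v\Var F_v\le(1+\Delta)\sum_v\Var F_v.
$$
Thus (c) holds with $\eta_0=\Delta$, and (ii) follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:lc}]
Write the map \eqref{eq:map} as $t\mapsto(y_v(t))_{v\in V}$, and let $X$ be the closure in $\PP^n\times(\PP^1)^V$ of its graph over $U$. This is an irreducible variety of dimension $n$. Let $h$ and $h_v$ be the pullbacks to $X$ of the hyperplane classes of $\PP^n$ and of the copy of $\PP^1$ indexed by $v$. These classes are nef, and $h_v^2=0$. We claim that
\begin{equation}\label{eq:mixed}
h^{n-|S|}\prod_{v\in S}h_v=P_{G[S]}(k)\qquad\text{for all }S\subseteq V.
\end{equation}
Both sides are $1$ when $S=\emptyset$. Otherwise, by Kleiman's transversality theorem \cite[Theorem III.10.8]{Har}, the left side is the number of points $t\in U\cap\Pi$ at which the functions $y_v$, $v\in S$, take prescribed general values, where $\Pi$ is a general affine subspace of dimension $|S|$.

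On $\Pi$, each $t_u$ with $u\notin S$ is a general affine function of $(t_v)_{v\in S}$. So for $v\in S$, the restriction of $\prod_{u\in N(v)}(t_v-t_u)$ to $\Pi$ is a polynomial of degree at most $k$ in these variables, and it is divisible by $t_v-t_u$ for each $u\in N(v)\cap S$. For every proper $k$-coloring $\sigma$ of $G[S]$, the point of $\Pi$ with $t_v=\sigma(v)$ for all $v\in S$ lies in $U$. Apply Lemma~\ref{lem:sol}(ii) to $G[S]$, with these restrictions as the polynomials $Q_v$, and with $M=1$, $L(v)=[k]$ and $c=\beta=(1,\dots,k)$. For all small nonzero prescribed values there are exactly $P_{G[S]}(k)$ solutions, and they lie in $U$. General values can be chosen small, so \eqref{eq:mixed} holds.

By \eqref{eq:mixed}, $h^{n-j}(\sum_vh_v)^j=j!\,p_j$. This sequence is log-concave by (F2), which is the stated inequality for $p_j$.

Finally, apply \eqref{eq:mixed} to the graph obtained from $G$ by adding $\ell-n$ isolated vertices, where $\ell\ge n$. For $z\in\R_{\ge0}^V$ we get
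$$
\Bigl(h+\frac1\ell\sum_{v\in V}z_vh_v\Bigr)^\ell=\sum_{S\subseteq V}\frac{\ell(\ell-1)\cdots(\ell-|S|+1)}{\ell^{|S|}}\,P_{G[S]}(k)\prod_{v\in S}z_v.
$$
The left side is log-concave in $z$ by (F2), and the right side tends to $g(z)$ as $\ell\to\infty$. Hence $g$ is log-concave.
\end{proof}

\section{Further problems}\label{sec5}

The bounds in Theorems~\ref{thm:count} and~\ref{thm:mix}(i) are polynomial even when $\Delta$ grows with $n$. The constant that our proof gives in Theorem~\ref{thm:mix}(ii) is not polynomial in $\Delta$, so the following part of Conjecture~\ref{conj:glauber} is not settled here.

\begin{problem}
For $k\ge\Delta+2$, is the mixing time of the Glauber dynamics bounded by a single polynomial in $n$ and $k$?
\end{problem}

The map \eqref{eq:map} changes with $k$, and we have not found one variety on which $P_G(k-1)$, $P_G(k)$ and $P_G(k+1)$ are consecutive intersection numbers of two nef classes. Theorem~\ref{thm:lc} nevertheless suggests that, for integer arguments, the order of $G$ in the theorem of Zhang and Dong~\cite{ZD} can be replaced by a bound close to the maximum degree.

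\begin{problem}\label{prob:welsh}
Does $P_G(k)^2\ge P_G(k-1)P_G(k+1)$ hold for every graph $G$ and every integer $k\ge\Delta(G)+1$?
\end{problem}

\end{document}
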